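\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\UU}{\mathcal U}
\newcommand{\BB}{\mathfrak B}
\newcommand{\tN}{\tilde N}
\newcommand{\st}{\sqsubseteq}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title[A periodic stable group]{Beware of odd Sylows!\\
A periodic stable group which is not locally finite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burnside's problem has a negative answer for stable groups: there is an infinite stable group in which every non-trivial element has odd prime order and generates its centralizer. For every odd prime $p$, the Sylow $p$-subgroups of a periodic stable group need not be conjugate, and their images in a definable quotient need not be Sylow subgroups.\\[4pt]
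{\sc Zusammenfassung.} Es gibt periodische stabile Gruppen, die nicht lokal endlich sind. F\"ur ungerade Primzahlen versagen in ihnen die Sylows\"atze.
\end{abstract}

\maketitle

The Sylow $p$-subgroups of a finite group are conjugate, and a quotient map carries them onto Sylow $p$-subgroups. Poizat and Wagner proved that for $p=2$ both facts remain true in every periodic stable group, for quotients by definable normal subgroups \cite{PW93,PW98}. For odd $p$ they assume the group to be soluble by finite. Behind this restriction stands Burnside's problem. Periodic linear groups are locally finite by Schur's theorem, and one would like to know whether stability is enough. We show that it is not.

\begin{theorem}\label{main}
For every odd prime $p$ there is a countably infinite simple group $M$, with stable first-order theory, such that:
\begin{enumerate}
\item Every non-trivial element of $M$ has odd prime order and generates its centralizer. Any two non-commuting elements generate an infinite periodic group.
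\item The maximal $p$-subgroups of $M$ have order $p$ and are not all conjugate.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For every odd prime $p$ there is a periodic stable group $W$, with a definable normal subgroup $H$ of index $p$, such that some maximal $p$-subgroup of $W$ is contained in $H$.
\end{corollary}

Without stability such groups are classical: Ol'shanskii obtained periodic quotients of hyperbolic groups by killing large powers one after another \cite{Ol}. Sela proved that torsion-free hyperbolic groups are stable \cite{S}, but this gives no information about their direct limits. Coulon, Fournier-Facio and Ho control the two-quantifier theory of certain torsion-free limits \cite{CFH}. For the relation between Burnside's problem and the algebraicity conjecture, see \cite{T}.

We embed a hyperbolic group $G$ in a group $\hat G$, prove that $\hat G$ is stable, and prove that a sentence true in $\hat G$ stays true when a large prime power of an element of $G$ is killed. A Henkin construction then produces $M$. Towers and the use of real trees come from the work of Sela and of Kharlampovich and Myasnikov \cite{KM}, but we do not use their quantifier elimination. Instead we attach surfaces along arbitrary elements, in the spirit of Hrushovski's amalgamation; compare \cite{KMS}. The induction in Theorem~\ref{lift} adapts the shrinking of cycles in links used by Louder and Touikan \cite{LT}, who build on \cite{DP}. The use of $\ell^2$-dimension to recognize a free extension is inspired by Jaikin-Zapirain \cite{J}.

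\medskip

We begin with the groups and the extensions to be used. A group is \emph{admissible} if it has no involution and the centralizer of every non-trivial element is abelian, malnormal, and either torsion-free or of prime order. These centralizers are its \emph{tori}. Finite and soluble subgroups of an admissible group are abelian, and the group acts freely on unordered pairs of distinct tori. Two subgroups \emph{meet} if they intersect non-trivially. A subgroup is \emph{full} if it contains every torus it meets, and $\overline H$ is the smallest full subgroup containing $H$. An admissible group is \emph{tame} if its non-abelian subgroups contain $F_2$, and any two non-commuting elements of infinite order have powers generating $F_2$. Admissible hyperbolic groups are tame.

A \emph{floor} replaces some members of a finite family of admissible groups, the \emph{base groups}, by one of the following.
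\begin{itemize}
\item An \emph{edge}: the free product $H*H'$ of two members, or $H*\ZZ$.
\item A \emph{pair of pants}: take non-trivial elements $a,b,c$ of the members, not all of order $3$. Let $\Pi$ be the Fuchsian group generated by three elements of the same orders with product $1$, and attach it by three edges along $\langle a\rangle,\langle b\rangle,\langle c\rangle$. For one base group $H$ this gives $\langle H,s,t\mid a\cdot sbs^{-1}\cdot tct^{-1}\rangle$.
\item An \emph{abelian floor}: $H*_CC'$, where $C$ is an infinite torus of $H$, the group $C'$ is torsion-free abelian, and $C'/C$ is finitely generated.
\end{itemize}
In the Bass--Serre tree a non-trivial element fixes a set of diameter at most $2$. The following facts follow in the usual way. The new group is admissible, and it is tame if the base groups are. Its tori are cyclic or conjugate to the old ones, with $C$ enlarged to $C'$. If $u,u'$ are non-trivial elements of a base group $H$ and $gug^{-1}$ commutes with $u'$, then $g\in C(u')H$. Finally $H\cap gHg^{-1}$ is abelian unless $g\in H$.

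A \emph{tower over $A$} is a group built by finitely many floors from a family consisting of $A$ and some cyclic groups of order $1$ or an odd prime, the \emph{bricks}. Its \emph{cost} is the number of edges and pairs of pants, minus the sum of the inverses of the orders of the bricks. If $r$ of the initial groups are non-trivial, connectedness shows that the cost $c$ is at least $(r-1)/2-r/3$. Thus
\begin{equation}\label{bricks}
r\le 6c+3,
\end{equation}
and the possible costs form a well-ordered set.

A tower is \emph{straight} if it is built from $A$ by steps $H*\ZZ$ and $H*\ZZ/q$, and by pants and abelian floors with the single base group $H$. Joining the bricks of a tower $T$ to $A$ at the start shows that $T*F$ is straight for some free group $F$ of finite rank. The cost increases by that rank.

A homomorphism from a tower to an admissible group $N$ is \emph{regular} if each $\Pi$ has non-abelian image and each $C$ has infinite image. If its restriction to the base factors through other admissible groups, the floors can be \emph{transported} to these. One attaches pants along the images, and replaces $C'$ by its pushout with the torus containing the image of $C$, modulo torsion. This preserves regularity, the cost, and the ranks of the groups $C'/C$.

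\medskip

Next we formulate the lifting property which will determine types. A \emph{cover} of $N$ is a homomorphism $\varphi:\tN\to N$ of admissible groups, with kernel $K$, such that:
\begin{enumerate}
\item[(C1)] every element of $N$ has a preimage of the same order;
\item[(C2)] if $h\ne1$ has the same order as $\varphi(h)$, then $\varphi$ maps the torus of $h$ isomorphically onto that of $\varphi(h)$;
\item[(C3)] if $\varphi(abc)=1$ and $\varphi(a),\varphi(b)$ do not commute, then $a\cdot kbk^{-1}\cdot k'ck'^{-1}=1$ for some $k,k'\in K$.
\end{enumerate}
A cover restricts to a cover of any subgroup of $N$. It is \emph{saturated} if every system of at most $|N|+\aleph_0$ equations, with prescribed images for the unknowns, is solvable as soon as its finite parts are. The preimage of $N$ in a sufficiently saturated elementary extension of $(\tN,N,\varphi)$ is a saturated cover. A \emph{section} over a subgroup of $N$ is a homomorphism lifting its inclusion.

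\begin{lemma}\label{cover}
{\rm(a)} A regular homomorphism from a floor to $N$ lifts to a cover if its restrictions to the base groups do. The given lifts are retained up to conjugation by $K$.

{\rm(b)} Let $D\to N$ be a homomorphism of admissible groups which is injective on the torus of every non-trivial element whose order it preserves. It extends to a cover with the following property: a finite system of equations over $D$ which is solved in the cover is also solved, above the same tuple of $N$, in a regular straight tower over $D$.
\end{lemma}

\begin{proof}
For (a), use (C1) for edges, (C3) for pants and (C2) for abelian floors. For (b), add straight floors transfinitely until (C1)--(C3) hold, enlarging a torus only when it is mapped injectively. New tori are cyclic, so the hypothesis on $D$ is preserved. The last property follows by induction along the chain. Finitely many relations in a floor follow from its defining relations and finitely many relations of the previous stage. We solve the latter in a finite tower and attach the last floor there.
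\end{proof}

We call $A\le N$ \emph{strong}, and write $A\st N$, if in every saturated cover every section over $A$ extends to $N$. By Lemma~\ref{cover} this is equivalent to the following: every solution in $N$ of a finite system over $A$ is the image of a solution in a regular straight tower over $A$.

A given tower solves a given system by virtue of finitely many relations. So if the torsion of $N$ has only finitely many orders, the existence of such a solution in a tower of given shape is an existential condition on finitely many elements of $A$ and of $N$. We shall use three consequences of the definition.
\begin{enumerate}
\item[(S1)] The relation $\st$ is transitive, and the union of a chain of strong subgroups is strong.
\item[(S2)] If $A\st N$, $A\le B\prec N$, and the torsion of $N$ has finitely many orders, then $A\st B$.
\item[(S3)] Let $A\st N$, let $C$ be an infinite torus of $A$, and let $C'\ge C$ be an abelian subgroup of $N$ with $C'/C$ finitely generated. Then $\langle A,C'\rangle=A*_CC'$, and this subgroup is strong.
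\end{enumerate}
In (S3), an extension of a section over $A$ is determined on $C'$ by (C2), which gives strongness. Applied to a cover extending $A*_CC'\to N$, the same remark gives an inverse to the map $A*_CC'\to\langle A,C'\rangle$.

\medskip

We now show that the towers in this criterion can be found inside $N$. Let $T$ be a straight tower over an infinite group $A$. Let $\UU$ be the algebra of operators affiliated with the von Neumann algebra of $T$; we use the dimension theory of $\UU$-modules \cite[Chapter 8]{Lu}, which is unchanged on passing to a larger group. A subgroup $L$ is \emph{small} if it is generated by finitely many elements and finitely many subgroups conjugate into $A$. Let $\beta(L)+1$ be the dimension of the module of derivations $L\to\UU$ which are inner on every $L\cap gAg^{-1}$.

\begin{lemma}\label{apart}
A small subgroup $H\neq1$ of $T$ can be taken apart in finitely many steps of two kinds. One either enlarges a group at hand inside its full closure, or presents it as a floor and replaces it by its base groups. The following hold.
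\begin{enumerate}
\item The terminal groups are finite or conjugate into $A$, and every $H\cap gAg^{-1}$ is conjugate under $\overline H$ into one of them.
\item The cost of the floors used, the finite terminal groups being counted as bricks, is at most $\beta(H)$.
\item If enlargement by conjugates of the groups $\Pi$ of $T$ is also allowed, then all pants and abelian floors used can be taken to be conjugates of those of $T$, over other base groups.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the number of floors of $T$. The action of $H$ on the tree of the last floor gives a finite graph of groups with small vertex groups. A vertex group of infinite index in $\Pi$ is the free product of a free group and its intersections with conjugates of $\langle a\rangle,\langle b\rangle,\langle c\rangle$. Refine the graph accordingly, and cut along the edges with trivial group.

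Consider a remaining factor which is neither finite nor conjugate into the previous stage. Its edge groups are non-trivial. Its vertex groups, other than those at base vertices, are infinite subgroups of conjugates of $C'$, or have finite index in conjugates of $\Pi$.

In the first case adjoin these conjugates of $C'$. The corresponding vertices become leaves of the quotient graph, and so are abelian floors. In the second case the vertex groups are orientable hyperbolic orbifolds. Cut them into pants, each cutting curve being an edge over a trivial brick. For (3), adjoin the conjugates of $\Pi$ instead. Then apply the induction hypothesis to the base groups. The groups $H\cap gAg^{-1}$ fix base vertices throughout, which gives (1).

Enlargement does not increase $\beta$, since a derivation into $\UU$ which vanishes on an infinite normal subgroup is zero. Abelian groups have trivial $H^1$ with coefficients in $\UU$, so the Mayer--Vietoris sequence gives
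\[\beta=\sum_v\beta(H_v)+\sum_e1/|H_e|\]
for each of our splittings. Now $\beta=-1/|L|$ for finite $L$, and $\beta=0$ for infinite $L$ which is abelian or conjugate into $A$. Also $\beta(\Pi)=1-1/|a|-1/|b|-1/|c|$. This gives (2).
\end{proof}

\begin{proposition}\label{honest}
Let $A\st N$ be infinite and tame. Every finite subset $Q$ of $N$ lies in a subgroup $T$ which is a tower over $A$, and such that $\overline T$ is the union of a chain of abelian floors over $T$. In particular $N$ is tame.
\end{proposition}

\begin{proof}
Consider the regular towers $\varphi:T\to N$ over $A$ whose image contains $Q$, and let $c$ be their least cost. Take one of cost $c$ for which the sum of the ranks of the groups $C'/C$ is minimal. Then $\varphi$ is injective on each $C'$: otherwise replace the first offending $C'$ by its image and transport the later floors. We prove that \emph{every} such tower of cost $c$ which is injective on each $C'$ is embedded. Since abelian floors cost nothing, both assertions follow.

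Let $g\in\ker\varphi$. As $A\st N$, the map $\varphi$ factors through a homomorphism $\psi$ from $T$ to a regular straight tower $T'$, with $\psi(g)=1$. Here we use that an element of an admissible group centralizes an abelian subgroup as soon as it commutes with one of its non-trivial elements.

Take $\psi(T)$ apart as in Lemma~\ref{apart}(3), and rebuild it as follows. Replace the infinite terminal groups by copies of $A$. Attach pants along arbitrary preimages. For an abelian floor, add free generators to the torus of a preimage of an element having infinite order in $N$. Finally identify the copies of $A$ and transport the floors. The result is a regular tower of cost at most $\beta(\psi T)$ whose image contains $Q$. Hence the derivations $\psi(T)\to\UU$ vanishing on $A$ form a module of dimension at least $c$.

Adding the same free factor to $T$ and $T'$, we may assume that $T$ is straight and that this dimension is at least its cost. Call the new target $\Gamma$; it is tame. Move every abelian floor down to the stage at which its torus first appears, merging floors on the same torus. The abelian floors at the bottom embed by (S3), and we absorb them into $A$. Each remaining one then extends a cyclic torus $\langle w\rangle$ which is conjugate neither into $A$ nor into an earlier $C'$.

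Pass from a stage $H_0$ of $T$ to the next stage $H$. The dimension of the derivations vanishing on $A$, whether of $H$ or of $\psi(H)$, increases by at most the cost of the floor. This is clear for free factors. For an abelian floor it holds because $w-1$ is invertible in $\UU$. For pants, put $b'=sbs^{-1}$ and $c'=tct^{-1}$. The two new values $d(s),d(t)$ satisfy a linear equation with coefficients $a(1-b')$ and $ab'(1-c')$, and these generate a right ideal of dimension $1$ since $\psi(\Pi)$ is infinite. So equality holds at every stage. Therefore $\psi$ is injective on the finite factors, and
\begin{equation}\label{kills}
\text{every derivation $H\to\UU$ vanishing on $A$ vanishes on $H\cap\ker\psi$.}
\end{equation}
Assuming that $\psi$ is injective on $H_0$, we shall prove that it is injective on $H$.

Introduce an unknown for the value of $d$ on each stable letter. Introduce an unknown $\xi$ for each finite factor and each $C'$, on which we put $d(z)=(z-1)\xi$. Impose one equation for each pants relator, and the equation $d(w)=(w-1)\xi$ for each abelian floor. This is a linear system, with a matrix $\Phi$ over $\ZZ H$. In any $H$-module its solutions give exactly the derivations which vanish on $A$ and are inner on the finite factors and the groups $C'$. The unknowns of a floor do not occur in the equations of lower floors. We note:
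\begin{enumerate}
\item[$(*)$] Let $H$ act on a set $E$, each $w$ and each $\Pi$ having only infinite orbits. If $\mu$ has entries in $\ell^2(E)$ and $\Phi^*\mu$ is finitely supported, then $\mu$ is finitely supported.
\end{enumerate}
Indeed, by downward induction, each entry of $\mu$ or a translate of it is invariant up to finite support under $w$, or under $b'$ and $c'$. Being square summable, it is finitely supported.

We claim that $\Phi^*$ is bounded below on $\ell^2(\Gamma)$. Otherwise $\Phi^*\mu=0$ for some $\mu\ne0$ in a Hilbert ultrapower of $\ell^2(\Gamma)$. Let $\eta$ be the highest non-zero entry of $\mu$. As $\psi(\Pi)$ is not amenable, $\eta$ belongs to an abelian floor, over a stage $H_1\le H_0$ say, and it is fixed by the corresponding $w$.

For $h\in H_1\setminus\langle w\rangle$, suitable powers of $w$ and $hwh^{-1}$ form a basis of a free group. A vector almost invariant under a basis element is concentrated on the words beginning with that element or its inverse. Hence $\eta\perp h\eta$, and the $H_1$-translates of $\eta$ span a copy of $\ell^2(E)$, where $E=H_1/\langle w\rangle$.

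Let $\Phi_1$ be the matrix of $H_1$, and let $r_w$ be the row expressing $d(w)$. Projecting to $\ell^2(E)$ we get $\Phi_1^*\mu'+r_w^*\eta=0$, and $\mu'$ is finitely supported by $(*)$. So $d(w)$ vanishes at the base coset for every solution of $\Phi_1$ in the module $\CC^E$ of all functions. But Shapiro's lemma gives a derivation $H_1\to\CC^E$ for which it does not vanish there. This derivation is inner on $A$, on the finite factors and on the groups $C'$, since they act freely on $E$. After subtracting an inner derivation it comes from a solution of $\Phi_1$. This contradiction proves the claim.

Now let $g\in H\cap\ker\psi$. By \eqref{kills}, the vector $r_g^*\delta_1$ is orthogonal to the solutions in $\ell^2(\Gamma)$. By the claim it equals $\Phi^*\mu$ for some $\mu$, which is finitely supported by $(*)$. As before, $d(g)(1)=0$ for every derivation $d:H\to\CC^\Gamma$. By Shapiro's lemma, $H\cap\ker\psi$ has no non-zero homomorphism to $\CC$. But this group is free: it acts on the tree of the floor with trivial edge groups, and its non-trivial vertex groups are torsion-free of infinite index in conjugates of $\Pi$. So it is trivial.
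\end{proof}

\begin{lemma}\label{full}
Let $D\st N$ be tame, and let $E$ be a full subgroup of $N$ with $D\cap E$ non-abelian. If a saturated cover of $E$ has a section over $E$, then every section over $D\cap E$ extends to $E$.
\end{lemma}

\begin{proof}
It suffices to extend the section to $H=\langle D\cap E,Q\rangle$ for finite $Q\subseteq E$. By Proposition~\ref{honest}, $H$ lies in a tower over $D$ inside $N$. Take $H$ apart inside $\overline H\le E$. The terminal group containing $D\cap E$ is equal to it, because $D\cap gDg^{-1}$ is abelian for $g\notin D$. Lift the other terminal groups by the global section, and reassemble by Lemma~\ref{cover}(a).
\end{proof}

\medskip

The main step is to prove that certain subgroups of ultraproducts are strong. All our ultrafilters are countably incomplete. A family of actions of admissible groups on pointed graphs is \emph{uniform} if the following hold with constants independent of the member.
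\begin{enumerate}
\item[(G1)] The graphs are hyperbolic and the actions are cobounded.
\item[(G2)] The actions are acylindrical.
\item[(G3)] For every $r$, the points which a non-trivial elliptic element moves by at most $r$ form a set of bounded diameter.
\end{enumerate}
The \emph{bounded part} of an ultraproduct of such groups consists of the elements moving the base point $o$ by a finite distance.

Actions on a point are uniform. So are the actions of free and abelian straight floors on their Bass--Serre trees. For straight pants over $H$ we use the graph on the cosets of $H$ with edges given by $s$ and $t$. It is a tree of copies of the hyperbolic tiling associated with $\Pi$, so the presentations relative to $H$ satisfy a uniform linear isoperimetric inequality.

The last example comes from an admissible hyperbolic group $G$ and an infinite torus $\langle u\rangle$. For large primes $q$ the group $G_q=G/\langle\!\langle u^q\rangle\!\rangle$ is hyperbolic, and its presentation relative to $\ZZ/q$ satisfies a linear isoperimetric inequality independent of $q$ \cite[Theorem 1.1, Lemma 5.3]{O1}. We let it act on its relative Cayley graph.

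In these two cases the isoperimetric inequality gives (G1). It also shows that the bounded part $D$ of an ultraproduct has the limit presentation. So $D$ is a pair of pants over $\prod H_i$, or
\[D=G*_{\langle u\rangle}\mathbf C,\qquad\mathbf C=\textstyle\prod\ZZ/q,\]
and it is admissible and relatively hyperbolic. Its action is acylindrical \cite[Proposition 5.2]{O2}. It also satisfies (G3). Indeed, by bounded coset penetration, the conjugates of an elliptic $h\ne1$ by the vertices of a geodesic which $h$ almost fixes lie in a finite set. If the geodesic starts at a point almost fixed by the torus of $h$, then distant vertices give different conjugates, so the geodesic has bounded length.

Since the hyperbolicity constant is uniform, (G2) and (G3) can be checked in bounded balls, and so they hold uniformly. This argument also shows that $G_q$ is admissible for large $q$. By (G3), normalizers of elliptic subgroups are computed in $D$, so every non-trivial torsion element of $G_q$ generates a malnormal subgroup of odd prime order.

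Now take a uniform family of groups, a finite or infinite sequence of straight floors over each, and the ultraproduct $N$ of the unions. We work in the corresponding ultrapower of the set-theoretic universe. Thus $N$ has stages $N_\nu$, indexed by possibly non-standard integers, and $N_\nu$ acts on a graph as above. Let $A$ be the bounded part of $N_0$. We assume that $A$ is non-abelian and that $N$ has infinitely many conjugacy classes of tori. Let $B$ be either the trivial group, or $N\cap\BB$ for an elementary substructure $\BB$ of the universe containing these data. If $B=1$ we put $\BB=\emptyset$.

\begin{theorem}\label{lift}
In a saturated cover of $N$, any two sections over $A$ and $B$ which agree on $A\cap B$ extend to a section over $N$.
\end{theorem}

\begin{proof}
We first record two geometric facts.
\begin{enumerate}
\item[(Y1)] Let $I$ be a geodesic of infinite length in the graph of $N_\nu$. The non-trivial elements of $N_\nu$ moving its ends by at most $|I|/100$ lie in a single loxodromic torus, whose axis follows the middle half of $I$ at finite distance.
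\item[(Y2)] Let $\lambda\ge1$, and let $L$ be the group of elements of $N_\nu$ moving $o$ by $O(\lambda)$. Let $g\in N$. If $u,u'\in L$ are non-trivial and $gug^{-1}$ commutes with $u'$, then $g\in C_N(u')L$. If $L\cap gLg^{-1}$ is non-abelian, then $g\in L$.
\end{enumerate}
An element as in (Y1) translates the middle of $I$, up to a finite error. It is loxodromic by (G3), and its axis follows $I$ by (G2). If two such elements did not commute, their commutator and its conjugates by them would have finite displacement along an infinite common segment. By (G2) these would commute, so both elements would normalize one torus, which is absurd.

For (Y2), the properties of floors reduce us to $g\in N_\nu$. Then $g$ carries the axis or the almost fixed set of $u$ to that of $u'$, and both are within $O(\lambda)$ of $o$. In the loxodromic case we correct $g$ by a power of $u'$. The second assertion is (Y1) for $[o,go]$.

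Let $\Omega$ be the set of tori of $N$. Choose $1\neq h_x\in x$ for each $x\in\Omega$, equivariantly. If $x$ meets a conjugate of $A$, take $h_x$ in that conjugate. Otherwise $x$ is cyclic at the first stage where it appears, and we take a generator there. If $x$ meets $B$, make the choice in $\BB$. Then $h_x$ lies in every conjugate of $A$, $B$ or $N_\nu$ which meets $x$.

\step{Rods.}
The \emph{rod} $gA$ is the set of tori meeting $gAg^{-1}$. If $B\ne1$ we define rods $gB$ likewise. By (Y2), tori of the rod $A$ which are conjugate in $N$ are conjugate under $A$, and an element carrying two of them into this rod lies in $A$. The same holds for $B$ by elementarity. In particular, distinct $B$-rods share at most one torus. Also by elementarity, one or two tori of the rod $B$ which can be conjugated into the rod $A$ are conjugate under $B$ to tori meeting $A\cap B$.

Let $Z$ be the complex whose cells are the sets of at most three tori lying in one rod. A \emph{lift} of an $N$-complex is an $\tN$-complex on which $K$ acts freely, with the given complex as quotient. The two sections lift the rods $A$ and $B$ to simplices whose vertices are tori of $\tN$. By the preceding remarks and (C2), the translates of these simplices form a lift $\tilde Z$ of $Z$, which we call standard.

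Let $\Delta$ consist of finitely many orbits of triples of tori, none of them in $Z$. Let $X=X(\Delta)$ have vertex set $\Omega$, all pairs as edges, and the triangles of $Z$ and $\Delta$. We shall prove that
\[\tilde Z\text{ extends to a lift of }X(\Delta).\]
This suffices. Fix a torus $x$ meeting $A$, and meeting $A\cap B$ if $B\ne1$, and let $\tilde x$ be its standard lift. For $g\in N$ let $s(g)$ be the preimage of $g$ which sends $\tilde x$ to an equal or adjacent vertex. Then $s$ extends both sections. Moreover $s(gg')=s(g)s(g')$ whenever $\{x,gx,gg'x\}$ is a cell of $X$. Any finite number of these equations can thus be satisfied, and the cover is saturated.

\step{Complexity.}
A \emph{circuit} at $x$ is a sequence of distinct triangles $\{x,y_{i-1},y_i\}$ of $\Delta$, for $1\le i\le m$, with the following properties. The $y_i$ are distinct, except that $y_0=y_m$ is allowed. No edge $\{x,y_i\}$ with $0<i<m$ lies in $Z$. Finally, either both end edges lie in $Z$, or they coincide and do not lie in $Z$. In the first case the circuit is a \emph{fan}, of length $m-\frac12$. In the second it is a \emph{wheel}, of length $m$.

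The \emph{joints} of a circuit are the gluings of consecutive sides, and for a fan the gluings of its two end sides to $Z$. The \emph{weight} of a joint is the least length of a circuit having it. Let $f$ be the number of orbits of sides of triangles of $\Delta$. As edges have trivial stabilizers, there are at most $f^2+f$ orbits of joints. List their weights in increasing order and pad the list with $\infty$ to this length. The \emph{complexity} of $\Delta$ is $f$ followed by this list. The lexicographic order on complexities is a well-order, and we use induction on it. The case $f=0$ is clear.

\step{Ungluing.}
Let $X^c$ be obtained from $X$ by detaching the sides of the triangles of $\Delta$, keeping the vertices, and regluing only as the joints prescribe. We claim that a lift of $X^c$ yields a lift of $X$. We restore the missing identifications one orbit at a time. Let $e',e''$ be two edges over $\{x,y\}$ which are to be identified.

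In the link of a vertex, contract all edges of $Z$ at that vertex to one point. Every circuit survives in $X^c$. So the identifications to be made join the components of this link along a forest, and the torus acts freely on the edges of the forest.

A gluing of the lifts of $e'$ and $e''$ depends on a parameter $k\in K$, and gives a lift away from the vertices. It extends over a vertex if, for each tree of the forest, the lift of that part of the link is equivariantly isomorphic to the pull-back of the fibre over the vertex. This is automatic if the stabilizer of the tree fixes one of its vertices, as happens for the tree containing $Z$: keep the isomorphism on that component and propagate it.

Otherwise the stabilizer is generated by a translation $c$. The condition is then that the holonomy along the axis be $K$-conjugate to the given lift $\tilde c$. This holonomy involves $k$ once for each end of the edge that occurs in a period of the axis. Write $\sim$ for $K$-conjugacy. Up to inversion, if there is any condition at all, we must solve one of the systems
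\[k\alpha\sim\tilde c;\qquad k\alpha\sim\tilde c\ \text{ and }\ k\alpha'\sim\tilde c';\qquad
k\alpha k^{-1}\alpha'\sim\tilde c;\qquad k\alpha k\alpha'\sim\tilde c,\]
where $\alpha,\alpha'\in\tN$ are fixed and the two sides have the same image in $N$.

The first system is trivial. In the second, $c\in x$ and $c'\in y$ do not commute, and we need a $K$-conjugate of $\tilde c$ whose product with $\alpha^{-1}\alpha'$ is $K$-conjugate to $\tilde c'$. This is given by (C3). In the last two, $c\in x$ and $\varphi(\alpha)$ carries $y$ to $x$, so neither $\varphi(\alpha)$ nor its square commutes with $c$. The third is therefore an instance of (C3). So is the fourth, if we write $k\alpha k\alpha'=(k\alpha)^2\alpha^{-1}\alpha'$ and look for $k\alpha$ among the $K$-conjugates of $\alpha$.

\step{Pieces.}
Glue the triangles of $\Delta$ only along the joints between two triangles. A component $R$ of the result is a \emph{piece}; its stabilizer $N_R$ acts cocompactly on it. Each vertex $\xi$ of $R$ has a label $\omega(\xi)\in\Omega$. A side which ends a fan is \emph{marked}, and we assign to it equivariantly a rod containing it.

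To lift $X^c$ we must choose equivariantly a $K$-class of lifts of each torus, the standard one for tori in rods. We must then lift each piece compatibly with these choices at its vertices, and with $\tilde Z$ along its marked sides.

A vertex $\xi$ is \emph{tight} if its stabilizer is non-trivial, or if two marked sides at $\xi$ have different rods. Give a tight vertex the group generated by its stabilizer and $h_\xi=h_{\omega(\xi)}$. This makes $R/N_R$ a finite complex of groups whose local groups embed in $N$. Let $P_R$ be its fundamental group and $\Gamma_R$ the image of $P_R$ in $N$. Thus $\Gamma_R$ is generated by $N_R$ and the elements $h_\xi$.

A \emph{string} $\sigma$ is a maximal connected set of marked sides of the development having the same rod $\rho_\sigma$. Its stabilizer $P_\sigma$ is finitely generated and contains $h_\xi$ for each of its tight vertices. The image $\Gamma_\sigma$ of $P_\sigma$ in $N$ stabilizes $\rho_\sigma$. If the label of a tight vertex lies in a rod, we also count this vertex as a string, with group $\langle h_\xi\rangle$.

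By (C2), a lift of a torus is determined by the lift of one non-trivial element. So the problem for $R$ is to lift $P_R\to N$ to $\tN$ subject to two conditions. The vertex groups must go into the chosen lifts of their labels. Each $P_\sigma$ must be lifted in the standard way for its rod, up to $K$-conjugacy. At a vertex which is not tight, the identification of fibres can then be chosen to fit.

If $1\ne\Gamma_\sigma$ lies in a torus $x$, we may \emph{turn} $\sigma$ by an element of $x$, applying this element equivariantly to its rod and its labels. The tight vertices of $\sigma$ have label $x$, and a lift of the element identifies the old problem with the new one. We turn strings until the number of orbits of tight vertices is minimal. After further turnings, every tight vertex with trivial stabilizer will still carry two different rods.

By induction, the problem can be solved for any proper subfamily of the orbits of pieces. If $\Gamma_R$ is abelian, a solution for the other pieces extends to $R$, by the chosen lift of a torus containing $\Gamma_R$. If $\Gamma_R$ is conjugate into $A$ or $B$, it extends by the standard lift. We therefore assume that
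\begin{equation}\label{nonterm}
\text{no $\Gamma_R$ is abelian, or conjugate into $A$ or $B$.}
\end{equation}

Glue the complexes of groups together by identifying tight vertices with conjugate labels, giving the new vertex the subgroup of the torus generated by the old groups. This requires a choice of conjugators, which we make later. We may assume that the result is connected, as different components give independent problems. Let $P$ be its fundamental group, a finitely presented group mapping to $N$, and let $\hat X$ be its development. The classes of triangles of $\hat X$ connected through edges are its \emph{sheets}. It remains to lift $P\to N$ so that each $P_\sigma$ is lifted in the standard way.

\step{Trees.}
Suppose that $P$ acts on a simplicial tree $S$ whose edges are labelled equivariantly by tori. Then the image of an edge stabilizer lies in the label. Suppose also that each string $\sigma$ is of one of two kinds:
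\begin{itemize}
\item $P_\sigma$ fixes a vertex $v_\sigma$;
\item $\rho_\sigma$ is a $B$-rod, and $P_\sigma$ preserves a subtree $S_\sigma$ with all labels in $\rho_\sigma$.
\end{itemize}

Place the vertices of $\hat X$ equivariantly in $S$. A tight vertex goes to a vertex fixed by its group, or else to an end of the axis of that group. Any other vertex goes to $v_\sigma$ or into $S_\sigma$ if it lies on a string $\sigma$, and otherwise anywhere. If $\xi$ was placed at a vertex, add there a pendant edge labelled $\omega(\xi)$, and move $\xi$ to its tip. Two vertices of a triangle cannot go to the same end, since the stabilizer of an end has metabelian, hence abelian, image.

The path joining $v_\sigma$ or $S_\sigma$ to a tight vertex $\xi$ of $\sigma$ is fixed by $h_\xi$, so it is labelled $\omega(\xi)$. Hence the path joining the ends of a marked side has all its labels in the rod of that side.

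Each triangle of $\hat X$ has a \emph{centre} in $S$, and the three edges leaving the centre towards its vertices give a triple of labels. Let $\Delta'$ consist of the orbits of those triples which are non-degenerate and not in $Z$. Send each edge of $\hat X$ to the path through the successive labels of the corresponding path in $S$. Send each triangle to the resulting tripod, filled in by its central triple. A vertex placed at an end is first replaced by a copy of the axis, which does not change the homotopy type.

This gives an equivariant map from a simply connected $P$-complex to $X(\Delta')$, sending each string into its rod. So a lift of $X(\Delta')$ solves our problem. We are therefore done if $\Delta'$ has smaller complexity than $\Delta$. Assume that it does not. We claim:
\begin{enumerate}
\item[$(\dagger)$] All triangles of a sheet have the same centre $v$. The path from $v$ to a tight vertex $\xi$ of the sheet is labelled $\omega(\xi)$ throughout. If the sheet has a marked side on a string $\sigma$ of the first kind, then $v=v_\sigma$.
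\end{enumerate}

Since $f$ has not dropped, no central triple is degenerate, and the sides of $\Delta$ correspond bijectively to those of $\Delta'$. Call a circuit preserved if its triangles have a common centre and their triples form a circuit of the same kind. Suppose that some circuit is not preserved, and take one of least length $l$, at the vertex $\xi$.

Consecutive centres of this circuit are comparable in the tree rooted at $\xi$, so one centre lies between $\xi$ and all the others. The triangles with this centre give a walk with distinct edges in a link of $X(\Delta')$. The walk is closed, or has both ends in $Z$. As the circuit is not preserved, the walk contains a circuit of length less than $l$.

Some joint of this new circuit is not the image of an old joint, for otherwise it would come from a proper subcircuit of the old one. On the other hand, every joint of weight less than $l$ persists, with no greater weight. So the list of weights has decreased, a contradiction. All circuits are thus preserved, and centres are constant on sheets.

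Consider next a marked side on a string of the first kind. At any vertex other than $v_\sigma$, its path has the same label on both sides. As central triples are non-degenerate, $v=v_\sigma$.

Finally, let $\xi$ be tight. If its stabilizer in $N_R$ is non-trivial, then an element with non-trivial image in $\omega(\xi)$ fixes the path from $v$ to $\xi$. If $\xi$ lies on a marked side of the sheet whose string is of the first kind, then $h_\xi$ fixes this path. Otherwise the labels of the path lie in two distinct $B$-rods, whose only common torus is $\omega(\xi)$. This proves $(\dagger)$.

\step{The scale.}
Let $\nu$ be the least stage containing a conjugate of each $\Gamma_R$. Fix finite generating sets for these groups, and conjugate each into $N_\nu$ so as to minimize the displacement of $o$ by its generators. Let $\lambda$ be the largest of these minima, or $1$ if they are all finite. Define $L$ as in (Y2). By (Y2) we can choose the conjugators defining $P\to N$ in $L$. So $P$ maps to $L$.

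Call a string \emph{high} if $\Gamma_\sigma$ is conjugate neither into $A$ nor into $N_{\nu-1}$. Its rod is then a $B$-rod $gB$, and $\nu\in\BB$, as $\nu$ is definable from generators of $g^{-1}\Gamma_\sigma g$. By elementarity we can choose $g$ in its coset so that these generators lie in $N_\nu$ and have minimal displacement. They then lie in $L$. By (Y2), after turning $\sigma$ if $\Gamma_\sigma$ is abelian, we have $g\in L$. We do this for all high strings.

Call a torus \emph{neutral} if it is not conjugate to the label of a tight vertex. Every $B$-rod contains neutral tori.

\step{The case $\lambda=1$.}
Here $\nu>0$ by \eqref{nonterm}. The group $L$ is a free product, an amalgam over a torus, or a pair of pants over $N_{\nu-1}$. Let $S$ be its Bass--Serre tree. Label an edge with non-trivial stabilizer by the torus containing that stabilizer, and label the other edges by neutral tori. If $\nu\in\BB$, choose the labels of the fundamental edges in $\BB$.

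A string which is not high fixes a vertex of type $N_{\nu-1}$, by (Y2); we take this vertex as $v_\sigma$. If $\nu\in\BB$, the translates of the fundamental edges by $B\cap L$ form a subtree, by elementarity, and its labels lie in the rod $B$. A translate of this subtree serves as $S_\sigma$ for a high string. So we may assume $(\dagger)$.

If $v$ is the centre of a sheet, then $N_R$ fixes $v$, and the label of each tight vertex meets the stabilizer of $v$ in $L$. If this stabilizer is abelian, so is $\Gamma_R$, which is excluded. If it is conjugate to $N_{\nu-1}$, it contains $\Gamma_R$. By the choice of $\nu$, some centre therefore has stabilizer conjugate to $\Pi$.

If $\nu\in\BB$, then $\Pi\le B$, so the corresponding $\Gamma_R$ is conjugate into $B$. This is excluded. Hence $\nu\notin\BB$, and no string is high. By $(\dagger)$ the pieces centred at a conjugate of $\Pi$ have no marked side. The tori of $\Pi$ other than the conjugates of those of $a,b,c$ first appear at stage $\nu$. So they lie in no rod, and are not labels of tight vertices of the other pieces.

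Solve the problem for the other pieces by induction. By (C3), lift $\Pi$ so that $a,b,c$ go into the chosen lifts of their tori. Use this lift to choose the lifts of the remaining tori of $\Pi$; by (Y2), these are conjugate in $N$ only if they are conjugate in $\Pi$. This lifts $N_R$, and by (C2) also $P_R$, for each remaining piece.

\step{The case of infinite $\lambda$.}
Let $Y$ be the real tree obtained by scaling the graph of $N_\nu$ by $1/\lambda$. The group $L$ acts on $Y$, and by the choice of $\lambda$ some $\Gamma_R$ has no fixed point.

If the generator of a loxodromic torus $x$ has translation length $o(\lambda)$ and its axis passes within $O(\lambda)$ of $o$, call the limit of this axis the \emph{line} $\ell_x$. It is fixed by $h_x$. By (Y1), distinct lines share no arc, the stabilizer of $\ell_x$ lies in $x$, and a non-trivial element can fix an arc only if that arc lies on a line.

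A string without a fixed point in $Y$ is high. Let $Y_\sigma$ be its minimal subtree. We have:
\begin{enumerate}
\item[(Y3)] If $Y_\sigma$ shares an arc with $\ell_x$, then $x\in\rho_\sigma$. If $\rho_\sigma\ne\rho_\tau$, every arc of $Y_\sigma\cap Y_\tau$ lies on a line.
\end{enumerate}
To see this, translate by $L$ so that $\rho_\sigma=B$. Then $Y_\sigma$ is a union of axes of elements of $B$, so its short arcs are approximated by geodesics $I\in\BB$ of length comparable to $\lambda$. The torus given by (Y1) is definable from $I$, which proves the first assertion.

For the second, let $\rho_\tau=\gamma^{-1}B$ with $\gamma\in L\setminus B$. Then $\gamma$ carries the ends of $I$ to within $|I|/300$ of points of $\BB$. By elementarity some $b\in B\cap N_\nu$ does the same. By (Y1), $b^{-1}\gamma$ lies in a torus $x\in\BB$, whose generator at stage $\nu$ belongs to $B$. As $\gamma\notin B$, the element $b^{-1}\gamma$ is an infinite power of that generator. The generator therefore has translation length $o(\lambda)$, and the middle half of $I$ lies on $\ell_x$. Letting $I$ vary proves (Y3).

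A minimal action of a finitely presented group on a real tree is a strong limit of geometric actions of the same group \cite{LP}. So there is a geometric $P$-tree $Y'$, with an equivariant morphism to $Y$, such that each $P_\sigma$ either fixes a point of $Y'$ or has its minimal subtree mapped into $Y_\sigma$. By \cite[Proposition 1.25]{G}, $Y'$ is a graph of actions whose non-degenerate vertex trees, the \emph{blocks}, are indecomposable or are arcs without interior branch points. Indecomposable means that any arc is covered by a finite chain of translates of any other, consecutive translates sharing an arc. Let $S_0$ be the bipartite tree of blocks and attaching points. The image in $Y$ of an indecomposable block is indecomposable. If it shares an arc with a line, it is contained in that line.

Suppose first that the image of some indecomposable block shares no arc with a line. The image $\Lambda$ of its stabilizer then acts on it with trivial arc stabilizers. By (Y3) and indecomposability, all strings whose minimal subtrees share an arc with the block have the same rod, and $\Lambda$ stabilizes this rod.

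By \cite[Theorem 5.1]{G}, either $\Lambda$ splits freely relative to the incident edge groups, or its action is dual to an arational measured foliation on a $2$-orbifold, or it acts on a copy of $\mathbb R$ with dense orbits. In the last case the image of the block would be a line, by (Y1). In the orbifold case, split $\Lambda$ along an essential two-sided simple closed curve of very small positive length in $Y$. The torus of this curve has no line, so its generator has positive length. Since there are only finitely many classes of tight labels, the torus is neutral if the curve is short enough.

Refine $S_0$ by this splitting of $\Lambda$ and collapse the old edges. We get a tree $S$ on which $P$ has no fixed point. Label its edges by the torus of the curve, or by a neutral torus in the free case, taken in the rod of the block if there is one. Then $S$ has the properties required above, and all its labels are neutral. By $(\dagger)$, every tight vertex is attached at the centre of each sheet containing it. As $\hat X$ is connected, all sheets have the same centre, and $P$ fixes it. This is a contradiction.

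Suppose finally that every indecomposable block maps into a line. Take $S=S_0$. If a block maps into $\ell_x$, label its edges by $x$. Any other block is an arc whose stabilizer has trivial image. By (Y3) all strings through it have the same rod, and we label its edges by a neutral torus, in that rod if there is one. Again the required properties hold by (Y3), and we may assume $(\dagger)$.

If the centre $v$ of a sheet were a block, then $N_R$ and all the $h_\xi$ would lie in its label, contrary to \eqref{nonterm}. So $v$ is a point of $Y'$, and $N_R$ fixes its image in $Y$. For a tight vertex $\xi$, either $h_\xi$ fixes $v$, or $v$ lies on a block mapping into $\ell_{\omega(\xi)}$. In both cases $h_\xi$ fixes the image of $v$. So every $\Gamma_R$ has a fixed point in $Y$, contrary to the choice of $\lambda$. This completes the induction.
\end{proof}

\medskip

We come to the model theory. Let $G$ be a non-abelian admissible hyperbolic group. Let $\hat G$ be the union of a sequence of straight floors over $G$, chosen as follows. We add infinitely often a factor $\ZZ$, and a factor $\ZZ/q$ for each prime order $q$ occurring in $G$. We attach pants infinitely often along every permitted triple. We adjoin roots so that every infinite torus becomes divisible, keeping the tori of each stage cyclic. The stages are hyperbolic by the combination theorem \cite{BF}, and $\hat G$ is also a valid choice of completion for each of them.

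Call \emph{rich} an ultrapower of $\hat G$, or an ultraproduct of groups $\hat G_q$, where $u$ is fixed and the primes $q$ tend to infinity. Ultrapowers of rich groups are rich. The torsion of a rich group has the same orders as that of $G$, and its infinite tori are $\mathbb Q$-vector spaces of uncountable dimension.

The bounded part of stage $0$ is $G$ or $G*_{\langle u\rangle}\mathbf C$, and a section over $G$ extends uniquely to it by (C2). So Theorem~\ref{lift} shows that $G$ is strong in every rich group $N$. It also shows that every $B=N\cap\BB$ is strong, since the intersection of $B$ with the bounded part is generated by $G$ and $B\cap\mathbf C$. By Proposition~\ref{honest}, rich groups are tame.

\begin{lemma}\label{embed}
Let $N$ be rich and let $G\le A\st N$ be countable. Every straight floor over $A$, whose finite factor if any has an order occurring in $G$, embeds over $A$ as a strong subgroup of $N$.
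\end{lemma}

\begin{proof}
For an abelian floor, embed $C'$ in the torus of $N$ containing $C$ and use (S3). For the other floors, choose stages $H_i$ of the factors of $N$ such that $A\le\mathbf H=\prod H_i$, and such that the next stage is the required floor with the corresponding parameters. Regard this next stage as stage $0$. Its bounded part is the same floor over $\mathbf H$. This group is strong by Theorem~\ref{lift}, and it contains the floor over $A$.

A section over the floor over $A$ can be restricted to $A$ and extended to $\mathbf H$, because $A\st N$. Together with the images of the new generators, this gives a section over the floor over $\mathbf H$, which extends to $N$.
\end{proof}

In particular $N$ contains $H*F$ for every countable subgroup $H$ and every free group $F$ of finite rank. By compactness, $N*F$ embeds over $N$ in an ultrapower of $N$, also when $F$ has infinite rank.

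\begin{proposition}\label{qe}
If $A\ge G$ is a countable strong subgroup of two rich groups $N$ and $N'$, then $N$ and $N'$ satisfy the same sentences with parameters in $A$.
\end{proposition}

\begin{proof}
We use induction on formulas, for all $N,N',A$ at once. Let $b\in N$, and take a countable $B=N\cap\BB$ containing $A$ and $b$. Then $B\st N$. It suffices to embed $B$ over $A$ as a strong subgroup of an ultrapower of $N'$.

By (S2), $A\st B$. By Proposition~\ref{honest}, the first $j$ elements of $B$ lie in a tower $T_j\le B$ over $A$, whose full closure $B_j$ in $B$ is a chain of abelian floors. Lemma~\ref{embed} embeds $T_j*F$ strongly in $N'$, and $T_j\st T_j*F$. By Lemma~\ref{embed} and (S1), $B_j$ also embeds strongly in $N'$ over $A$.

Let $U$ be a non-principal ultrafilter on $\omega$, and let $E=\prod_UB_j$. Then $E$ contains $B$ and is a full subgroup of $B^U$. We also regard it as a subgroup of $N'^U$.

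We have $E\st N'^U$. Indeed, by Proposition~\ref{honest} and the preceding remark, each finite tuple of $N'$ lies in a straight tower over $B_j$ inside $N'$, which we may take to end with a free factor. By Theorem~\ref{lift}, with stage $0$ acting on a point, $E$ is strong in an ultraproduct of such towers. This gives the required solutions of finite systems.

Next, $\BB$ is elementary in the ultrapower of the universe, so $B\st N^U$. Hence $B\st B^U$ by (S2). Consider a section over $B$ in a saturated cover of $N'^U$. This cover has a global section, because $G\st N'^U$. By Lemma~\ref{full} the given section extends to $E$, and from there to $N'^U$. Thus $B\st N'^U$.
\end{proof}

\begin{proposition}\label{stable}
The theory of $\hat G$ is stable.
\end{proposition}

\begin{proof}
Let $N$ be an ultrapower of $\hat G$. An isomorphism over $G$ between strong subgroups of $N$ is elementary, whatever their size. To see this, take $\BB$ countable and elementary in the universe expanded by the two subgroups and the isomorphism. The traces of the two subgroups on $\BB$ are strong in $N\cap\BB$, by the criterion with towers, and hence in $N$. Now apply Proposition~\ref{qe}.

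Every infinite subset of $N$ lies in a strong subgroup $A_0\ge G$ of the same size, and we may assume that $N$ realizes all types over $A_0$. We shall prove that every $b\in N$ lies in a strong subgroup which is countably generated over $A_0$. By Proposition~\ref{honest} there are at most $|A_0|$ quantifier-free types of finite tuples over $A_0$. It will follow that there are at most $|A_0|^{\aleph_0}$ types over $A_0$, which gives stability.

Let $A=\overline{A_0}$. It is strong by (S1) and (S3), and being full it is malnormal in every tower over it inside $N$. For $J\subseteq N$, let $\operatorname{cl}(J)$ be the smallest full subgroup which contains $A\cup J$ and contains every $g$ such that it meets $gAg^{-1}$.

\smallskip
(a) \emph{If $J$ is countable, then $\operatorname{cl}(J)=\overline{\langle A,J'\rangle}$ for some countable $J'$.}

For a tuple $\bar x$ of length $n$, the group $\overline{\langle A,\bar x\rangle}$ is a directed union of small groups $H$ with $\beta(H)\le n$. Place such an $H$, together with finitely many conjugators, in a tower over $A$. By Lemma~\ref{apart} and \eqref{bricks}, the elements $g$ for which $gAg^{-1}$ meets $\overline{\langle A,\bar x\rangle}$ fall into at most $6n+3$ double cosets $\overline{\langle A,\bar x\rangle}gA$. Adjoin representatives, and repeat $\omega$ times.

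\smallskip
(b) \emph{If $J$ is countable, there is a countable $J'\supseteq J$ such that, for every section over $\operatorname{cl}(J')$ in a saturated cover of $N$, its restriction to $\langle A,J\rangle$ extends to $N$.}

For each finite $j\subseteq N$ choose a tower $T_j\le N$ over $A$ containing $j$, and a non-trivial free group $F_j$ with $T_j*F_j$ straight. Let $N^*$ be the ultraproduct of the groups $T_j*F_j$ along an ultrafilter containing the sets $\{j:j\ni x\}$. It contains $N$ diagonally, and it is tame, being a subgroup of a rich group. The ultrapower $\mathbf A$ of $A$ is malnormal in $N^*$. Take a countable $B=N^*\cap\BB$ containing $J$.

Apply Theorem~\ref{lift} with $\mathbf A$ as stage $0$, acting on a point. It shows that $\mathbf A$ and $D=\langle\mathbf A,B\rangle$ are strong in $N^*$. Moreover
\[D=\mathbf A*_{\mathbf A\cap B}B.\]
Indeed this amalgam is admissible, as its edge group is malnormal in $B$, and its tori are cyclic or conjugate into a factor. So it extends to a cover by Lemma~\ref{cover}(b), and the section given by the theorem is inverse to the map onto $D$.

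Let $E$ be the set of elements of $N^*$ represented by a sequence lying in $\operatorname{cl}(J'')$ for some countable $J''\subseteq N$. It is a full subgroup containing $\mathbf A$ and $N$, and it contains every $g$ such that it meets $g\mathbf Ag^{-1}$. Consider the action of $D\cap E$ on the tree of the amalgam. By the last property, the edges with non-trivial stabilizer form a single orbit, that of the fundamental edge. Hence $D'=\langle\mathbf A,B\cap E\rangle$ is a free factor of $D\cap E$.

A saturated cover of $N^*$ with a section over $D'$ has a global section, since $\mathbf A\st N^*$. So the section over $D'$ extends to $D\cap E$, and then to $E$ by Lemma~\ref{full}. Therefore every solution in $N$ of a finite system over $\langle A,J\rangle$ comes from a regular tower over $D'$ mapping to $N^*$.

As $B$ is countable, there is one countable $J'\supseteq J$ such that all elements of $D'$ are represented by sequences in $\operatorname{cl}(J')$. The finitely many conditions describing the tower hold at some coordinate $j$. There the parameters lie in $\operatorname{cl}(J')$, and the images of the new generators lie in $N*F_j$, hence in an elementary extension of $N$. So the images can be found in $N$. The solution thus comes from a regular tower over $\operatorname{cl}(J')$, and (b) follows from Lemma~\ref{cover}(a).

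\smallskip
Start with $J=\{b\}$, and alternate (a), (b) and Proposition~\ref{honest} $\omega$ times. We obtain a countable $J$ such that $\langle A,J\rangle$ is an increasing union of towers $T_n$ as in that proposition, such that $\operatorname{cl}(J)=\overline{\langle A,J\rangle}$, and such that (b) holds with $J'=J$. A section over $\langle A,J\rangle$ extends uniquely to each $\overline{T_n}$, hence to $\operatorname{cl}(J)$. By (b), $\langle A,J\rangle\st N$.

We may suppose that $J$ consists of generators of the $T_n$ over $A$. Each $T_n$ is finitely presented over $A$ among admissible groups. Choose a countable $J_0\subseteq A$ containing the parameters of these presentations, and enumerated so that each element commutes with a non-trivial element of the group generated by $A_0$ and its predecessors.

Consider a section over $\langle A_0,J_0,J\rangle$. Its restriction to $A_0$ extends to $A$, and by (C2) this extension agrees with it on $J_0$. Together they define a section over each $T_n$, hence over $\langle A,J\rangle$, and this extends to $N$. So $\langle A_0,J_0,J\rangle$ is the required strong subgroup.
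\end{proof}

\medskip

It remains to pass to a periodic limit. Let $\theta$ be a sentence with parameters in $G$ which is true in $\hat G$, and let $\langle u\rangle$ be an infinite torus of $G$. Then $\theta$ is true in $\hat G_q$ for all sufficiently large primes $q$. Otherwise an ultraproduct of counterexamples and an ultrapower of $\hat G$ would be two rich groups, with $G$ strong in both, contradicting Proposition~\ref{qe}.

\begin{proof}[Proof of Theorem~\ref{main}]
We build a direct system $G^0\to G^1\to\cdots$ of non-abelian admissible hyperbolic groups. At each step we keep a finite list of sentences with parameters in $G^n$ which are true in $\hat G^n$. A sentence once listed stays on the list.

Start with $G^0=P_1*P_2$, where $P_1,P_2$ have order $p$, and list the following facts.
\begin{itemize}
\item $P_1$ and $P_2$ are non-trivial and not conjugate.
\item For all non-trivial $a,b,c$, not all of order $3$, there are $s,t$ with $a\cdot sbs^{-1}\cdot tct^{-1}=1$.
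\item If $w(x,y)^p=1$ for all words $w$ of length at most $l$, then $x$ and $y$ commute.
\end{itemize}
The last holds for some $l$ by compactness, since ultrapowers of $\hat G^0$ are tame. Then carry out each of the following countably many tasks at some step.
\begin{enumerate}
\item Given a sentence with parameters, list it or its negation.
\item Given a listed sentence $\exists x\,\theta(x)$, pass to a stage of $\hat G^n$ containing a witness $g$, and list $\theta(g)$.
\item Given a formula $\theta(\bar x,\bar y)$, list a sentence saying that it does not order any sequence of some finite length. One is true by Proposition~\ref{stable}.
\item Given an element of infinite order, let $\langle u\rangle$ be its torus and pass to $G^n_q$, for a prime $q$ so large that all listed sentences stay true.
\item Given an odd prime $q$, list the sentence saying that every element of order $q$ generates its centralizer.
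\end{enumerate}

Let $M$ be the direct limit. By (1), (2) and induction on formulas, a sentence holds in $M$ exactly when it is eventually listed. So $M$ is stable by (3). It is admissible, and by (4) and (5) every non-trivial element has odd prime order and generates its centralizer. As finite subgroups are abelian, two non-commuting elements generate an infinite group.

A $p$-subgroup of $M$ has exponent $p$. It is abelian by the third initial sentence, and so has order at most $p$. Thus $P_1$ and $P_2$ are non-conjugate maximal $p$-subgroups.

Finally, $M$ has an element $b$ of order different from $3$. Otherwise any two elements would generate a finite group, and $M$ would be abelian. By the second initial sentence, $b$ lies in the normal closure of every non-trivial element, and every element is the product of a conjugate of $b$ and a conjugate of $b^{-1}$. So $M$ is simple.
\end{proof}

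\begin{proof}[Proof of Corollary~\ref{cor}]
The wreath product $W=M\wr\ZZ/p$ is periodic, and it is stable because it is interpretable in $M$. Its base group $H=M^p$ is definable: it is the set of products of a conjugate of $(b,\dots,b)$ and a conjugate of its inverse. The group $S=P_1\times P_2\times\dots\times P_2$ is a maximal $p$-subgroup of $H$. So it is normal in any $p$-subgroup of $W$ containing it. An element outside $H$ which normalized $S$ would permute the factors cyclically, and would make $P_1$ and $P_2$ conjugate in $M$. Hence $S$ is a maximal $p$-subgroup of $W$.
\end{proof}

The group $M$ has unbounded exponent. It has no infinite abelian subgroup, so by \cite{BL} it is not superstable. Our construction therefore leaves open whether stable groups of finite exponent, stable $p$-groups, or periodic $\omega$-stable groups are locally finite.

\begin{thebibliography}{PW98}

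\bibitem[BL]{BL} C.~Berline and D.~Lascar, \emph{Superstable groups}, Ann. Pure Appl. Logic 30 (1986).

\bibitem[BF]{BF} M.~Bestvina and M.~Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992).

\bibitem[CFH]{CFH} R.~Coulon, F.~Fournier-Facio and M.-C.~Ho, \emph{First-order theory of torsion-free Tarski monsters}, arXiv:2508.21244.

\bibitem[DP]{DP} T.~Delzant and L.~Potyagailo, \emph{Accessibilit\'e hi\'erarchique des groupes de pr\'esentation finie}, Topology 40 (2001).

\bibitem[G]{G} V.~Guirardel, \emph{Actions of finitely generated groups on $\mathbb R$-trees}, Ann. Inst. Fourier 58 (2008).

\bibitem[J]{J} A.~Jaikin-Zapirain, \emph{Free $\mathbb Q$-groups are residually torsion-free nilpotent}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem[KM]{KM} O.~Kharlampovich and A.~Myasnikov, \emph{Elementary theory of free non-abelian groups}, J. Algebra 302 (2006).

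\bibitem[KMS]{KMS} O.~Kharlampovich, A.~Myasnikov and R.~Sklinos, \emph{Fra\"iss\'e limits of limit groups}, arXiv:1807.08131.

\bibitem[LP]{LP} G.~Levitt and F.~Paulin, \emph{Geometric group actions on trees}, Amer. J. Math. 119 (1997).

\bibitem[LT]{LT} L.~Louder and N.~Touikan, \emph{Strong accessibility for finitely presented groups}, Geom. Topol. 21 (2017).

\bibitem[Lu]{Lu} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[Ol]{Ol} A.~Yu.~Ol'shanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. 3 (1993).

\bibitem[O1]{O1} D.~Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).

\bibitem[O2]{O2} D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[PW93]{PW93} B.~Poizat and F.~O.~Wagner, \emph{Sous-groupes p\'eriodiques d'un groupe stable}, J. Symbolic Logic 58 (1993).

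\bibitem[PW98]{PW98} B.~Poizat and F.~O.~Wagner, \emph{Liftez les Sylows! Une suite \`a ``Sous-groupes p\'eriodiques d'un groupe stable''}, arXiv:math/9803161.

\bibitem[S]{S} Z.~Sela, \emph{Diophantine geometry over groups VIII: stability}, Ann. of Math. 177 (2013).

\bibitem[T]{T} K.~Tent, \emph{From the Cherlin--Zilber Conjecture via sharply $2$-transitive groups to the Burnside problem}, arXiv:2606.18207.

\end{thebibliography}

\end{document}
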